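\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Over}[Thm]{Overview}
\renewcommand{\qedsymbol}{\textbf{q.e.d.}}

\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Zx}{\widehat{\mathbb{Z}}^{\times}}
\newcommand{\Xb}{\overline{X}}\newcommand{\Fb}{\overline{F}}
\newcommand{\CE}{\mathcal{E}}\newcommand{\CH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\reg}{reg}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Higher Chow cycles on the boundary of orthogonal Shimura
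varieties and non-critical values of standard $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We study the extensions of Hodge structures which join the cusps of an
orthogonal Shimura variety to its interior. They come from higher Chow
cycles, and we compute their regulators. Our main result,
Theorem~\ref{main}, concerns a self-dual regular algebraic cuspidal
representation $\Pi_0$ of $GL_{2g+1}$ over $\Q$, for any $g\ge1$, and a
non-critical positive integer $m$ below its smallest positive Hodge
number; there is a local condition if $m=1$. It produces a higher Chow
cycle whose regulator is $\pi^{g+1}L(m,\Pi_0)/L(m+1,\Pi_0)$ up to a
non-zero algebraic factor, in agreement with the conjectures of
Beilinson and Deligne. This applies to all even symmetric powers of
non-CM modular forms of higher weight.
\end{abstract}

\tableofcontents

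\setcounter{section}{-1}
\section{Introduction}

Let $j:X\hookrightarrow X^*$ be the Baily--Borel compactification of a
Shimura variety, and $i$ the inclusion of a boundary stratum. Burgos and
Wildeshaus \cite{BW} computed the Hodge modules $i^*j_*\Q$ from the
cohomology of a unipotent group and of an arithmetic group
$\overline H_C$. The weight filtration of their answer splits, and at a
zero-dimensional stratum the group $\overline H_C$ only supplies
multiplicities of Tate structures. The arithmetic of the boundary must
therefore lie in the way it is attached to the interior. According to
Harder \cite{Ha}, this attachment should produce the extensions of
motives predicted by Beilinson \cite{Be}, with regulators given by
ratios of $L$-values.

Our purpose is to establish this for Shimura varieties of signature
$(2,n)$, with $n$ even. At a cusp, $\overline H_C$ is the fundamental
group of a hyperbolic manifold of dimension $n-1$. We turn its cohomology
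classes into higher Chow cycles $\xi$ on a toroidal compactification.
Starting from a self-dual regular algebraic cuspidal representation
$\Pi_0$ of $GL_{2g+1}$, Theorem~\ref{main} finds a variety and a cycle
for which the norm $R(\xi)$ of the regulator satisfies
\[
R(\xi)\ \in\ \pi^{-g-1}\,\frac{L'(1-m,\Pi_0)}{L(-m,\Pi_0)}\cdot
\Qb^\times .
\]
Here $L(-m,\Pi_0)$ is a critical value, and $L(s,\Pi_0)$ has a simple
zero at $s=1-m$. This is the quotient of Beilinson's formula at $1-m$ by
Deligne's formula at $-m$. For symmetric powers of modular forms the
critical value is known, and we obtain a formula for the non-critical
value alone (Corollary~\ref{sym}). Remark~\ref{scope} explains the
relation to the conjectures, and what is not proved here.

The known regulator formulae for cusp forms on higher rank groups rest on
Eisenstein symbols of modular curves, pushed forward to a larger variety.
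They concern products of two modular curves \cite{Be,KLZ}, Hilbert and
Picard surfaces \cite{Ki,Sh}, and the groups $GSp_4$ and $GSp_6$
\cite{Le,BCLR}. See \cite{ABH} for a recent account. The formula of
\cite{KLZ} covers the symmetric square, that is, the case $g=1$. To our
knowledge, no such formula was available for cusp forms on $GL_N$ with
$N$ arbitrarily large.

Several of our ideas have precedents. The constant term of an Eisenstein
series as a source of regulators is Harder's. Goncharov \cite{Go}
realized volumes of hyperbolic manifolds as regulators of mixed Tate
motives; our construction can be seen as an analogue for harmonic forms
of positive degree. Looijenga \cite{Lo2}, Nair (see \cite{Lo2}) and
Silliman \cite{Si} found non-split Tate extensions at the boundary of
Siegel and Hilbert varieties. That the Hodge star on the cohomology of
an arithmetic group should be governed by regulators is the theme of
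Prasanna and Venkatesh \cite{PV}. We use the local Hecke operators of
\cite{Lo1}, pseudo-Eisenstein forms as in \cite{RS}, and theta lifts of
the kind studied in \cite{FM}. Auxiliary automorphic representations
serve to isolate one $L$-value in \cite{Ch} as well. The main new point
is the identity of Lemma~\ref{point}. It identifies the regulator with a
residual Eisenstein series, modified by a parallel operator that exists
only in the middle degree.

Sections~\ref{s1} and \ref{s2} contain the notation and the statements.
Sections~\ref{s3}--\ref{s7} prepare the proofs, which are completed in
Section~\ref{s8}. Overview~\ref{over} gives more details.

\medskip\noindent\textbf{Notations and Conventions:}
We regard $\Qb$ as a subfield of $\C$, and write $x\sim y$ if
$x\in\Qb^\times y$. The letter $c$ stands for a non-zero algebraic
constant, which may change from one occurrence to the next. Automorphic
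$L$-functions have centre $1/2$ and contain no Gamma factors. The ring of
ad\`eles of $\Q$ is $\A=\R\times\A_f$. A form lies in $F^p$ (resp.\
$\Fb^p$) if it has at least $p$ holomorphic (resp.\ antiholomorphic)
differentials. A cohomology class is \emph{interior} if it comes from
cohomology with compact support. For $d\ge 2k$, we write $[2^k]_d$ for
the representation of $O(d)$ spanned by the tensors $w\otimes w$, where
$w=w_1\wedge\dots\wedge w_k$ and the $w_i$ span a totally isotropic
subspace of $\C^d$. It is irreducible, of highest weight
$(2,\dots,2,0,\dots,0)$.

\section{Cusps of orthogonal Shimura varieties}\label{s1}

Fix integers $k,m\ge1$ with $n:=2k+2m\ge6$, and a quadratic space $(V,q)$
over $\Q$ of signature $(1,n-1)$. Put $H:=SO(V)$. Let $G$ be the special
orthogonal group of the sum of $V$ and a hyperbolic plane. An isotropic
line in that plane has stabilizer $P=(\mathbb G_m\times H)\ltimes V$. The
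Hermitian domain of $G$ is
\[
D=\{z=x+iy\in V_\C : q(y)>0\}=G(\R)/K_\infty ,
\qquad K_\infty=SO(2)\times SO(n).
\]
The group $P(\R)$ acts transitively on it, by $z\mapsto thz+x_0$. We use
the invariant K\"ahler form $L:=-i\partial\bar\partial\log q(y)$.

Let $S$ be a sufficiently large finite set of primes. Let
$K=K_SK^S\subset G(\A_f)$ be a neat compact open subgroup, hyperspecial
outside $S$, and contained in a compact group $K_0$ with
$G(\A_f)=P(\A_f)K_0$. The Shimura variety
\[
X:=G(\Q)\backslash D\times G(\A_f)/K
\]
has dimension $n$ and is defined over $\Q$. The boundary strata of $X^*$
have dimension $0$ or $1$; we call the former \emph{cusps}. Fix a smooth
projective toroidal compactification $\Xb$ over $\Q$ with normal
crossings boundary, as in \cite[Section~8]{BW} and \cite[12.4]{P1}. Let
$Z\subset\Xb$ be the inverse image of the cusps.

Consider the covering
\[
\rho:\ U:=P(\Q)\backslash D\times G(\A_f)/K\longrightarrow X .
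\]
There is one component of $U$ for each cusp. Define
$r:U\to\R_{>0}$ by $r(z,g)=q(y)^{1/2}|t|_f$, for
$g\in V(\A_f)(t,h)K_0$. Then $U$ is a bundle of compact tori, with
coordinate $x$, over $Y\times\R_{>0}$. Here $Y$ is a finite union of
hyperbolic manifolds $\overline H_C\backslash\{q(y)=1\}^+$. Let $\CE_j$ be
the $j$-th cohomology of the fibres. It is the rational local system on
$Y$ attached to $\bigwedge^jV^\vee$. The theorem of Burgos and Wildeshaus
\cite[Thm.~2.9]{BW} identifies the stalks of $j_*\Q$ at the cusps with
$\bigoplus H^i(Y,\CE_j)$, the summand of index $j$ being of Hodge type
$(j,j)$.

The torus embeddings at the cusps give a partial compactification
$\widehat U\supset U$ containing $Z$. The map $\rho$ extends to
$\widehat U\to\Xb$, and is an open immersion near $Z$
\cite[Section~8]{BW}, \cite[Ch.~III]{AMRT}. The variety $Z$ is projective
and is a finite union of torus orbits. If $N>1$ is congruent to $1$
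modulo a sufficiently divisible integer, then $z\mapsto Nz$ defines a
finite map $[N]:\widehat U\to\widehat U$ of degree $N^n$. It satisfies
$[N]^{-1}Z=Z$, and is the $N$-th power map on each orbit.

Let $a=\sum_I a_I\otimes z_I$ be a form on $Y$ with values in $\CE_j$,
where the $z_I$ are exterior products of linear coordinates. With the
$P(\R)$-invariant vector field $v:=\sum y_l\,\partial/\partial x_l$, we
define forms on $U$ by
\[
\varphi_\theta(a):=\sum_I a_I\wedge(dx+i\theta\,dy)_I ,\qquad
\eta^\pm(a):=i\int_0^{\pm1}\iota_v\varphi_\theta(a)\,d\theta ,\qquad
\eta:=\eta^+-\eta^- .
\]

\begin{Lem}\label{homotopy}
(a) The maps $\varphi_\theta$ commute with $d$. We have
$\varphi_1(a)\in F^j$, $\varphi_{-1}(a)\in\Fb^j$, and
\[
\varphi_{\pm1}(a)-\varphi_0(a)=d\eta^\pm(a)+\eta^\pm(da).
\]
(b) The map $\varphi_0$ induces an isomorphism
$\bigoplus H^i(Y,\CE_j)\cong H^*(U)$ defined over $\Q$. The same holds
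with compact supports along $Y$.
\end{Lem}

\begin{proof}
For (a), note that
$\partial_\theta\varphi_\theta=i\mathcal L_v\varphi_\theta$, and apply
Cartan's formula. For (b), average over the tori. The resulting
decomposition is rational, since $[N]^*$ acts on the summand of index $j$
by $N^j$.
\end{proof}

We need some facts from the classification of Vogan and Zuckerman
\cite{VZ}; see also \cite[VI.4]{BoW}. Among the irreducible unitary
representations of $H(\R)$ on which $-1$ acts trivially, exactly one has
non-zero cohomology in degree $k$ with coefficients in
$\bigwedge^kV^\vee$. Call it $\tau_k$. Its infinitesimal character is
\begin{equation}\label{infchar}
(m+k,\dots,m+1,\ m-1,\dots,1,0).
\end{equation}
Its lowest $K$-type is $[2^k]_{n-1}$, and this type supports the
cohomology. It is a quotient of the principal series induced from
$|\cdot|^{m-1}\otimes[2^k]_{n-2}$.

\section{Statement of the main result}\label{s2}

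Let $W:=W_nH^n(X,\Q)$ be the image of $H^n(\Xb,\Q)$. It is pure of weight
$n$. A class
\[
\xi\in H^{n+1}_{\mathcal M}(\Xb,\Q(n-k))=CH^{n-k}(\Xb,2m-1)_\Q
\]
has as its Hodge realization an extension of $\Q(k-n)$ by $H^n(\Xb)$.
By push-out we get an extension of $\Q(k-n)$ by $W$.

\begin{Def}
Let $e$ be an element of this extension lifting the rational generator
of $\Q(k-n)$. Choose $e'\in F^{n-k}$ and $e''\in\Fb^{n-k}$ congruent to
$e$ modulo $W_\C$, and put
\[
\reg(\xi):=e'-e''\ \in\ W_\C/(F^{n-k}+\Fb^{n-k})
=\bigoplus_{k<p<n-k}W^{p,n-p}.
\]
We extend $\reg$ linearly to coefficients in $\Qb$. If $\reg(\xi)$ is
interior, we denote by $R(\xi)$ a square root of
$\int_X\reg(\xi)\cup\reg(\xi)$.
\end{Def}

Up to a rational multiple of $(2\pi i)^{k-n}$, the class $\reg(\xi)$ is
the image of Beilinson's real regulator.

Let $\Pi_0$ be a self-dual regular algebraic cuspidal representation of
$GL_{2g+1}(\A)$, with $g\ge1$. Its archimedean parameter has the form
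\[
\mathrm{sgn}^\epsilon\oplus I_{\ell_1}\oplus\dots\oplus I_{\ell_g},
\qquad \ell_1>\dots>\ell_g>0,
\]
where the $\ell_i$ are integers and $I_\ell$ is induced from the
character $(z/\bar z)^\ell$ of $\C^\times$. Consider the following
conditions on $m$.
\begin{enumerate}
\item[(H1)] $1\le m<\ell_g$ and $m\equiv\epsilon+1 \pmod 2$.
\item[(H2)] If $m=1$, then at some prime the Langlands parameter of
$\Pi_0$ does not have the trivial representation as a direct summand.
\end{enumerate}
Condition (H1) lists all the non-critical integers in the range
$1\le m<\ell_g$. It implies that $m+1$ is critical. Condition (H2) holds,
for example, if $\Pi_0$ is square integrable at some prime.

\begin{Thm}\label{main}
Assume (H1) and (H2). Then there are $k$, $V$, $K$ as in
Section~\ref{s1} and a class
$\xi\in CH^{n-k}(\Xb,2m-1)\otimes\Qb$, defined over $\Q$ and supported on
$Z$, with the following properties.

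\smallskip\noindent
(a) The class $\reg(\xi)$ is non-zero, interior, primitive, and of type
$(n/2,n/2)$. It is an eigenvector of the Hecke operators which define the
standard Euler factors outside $S$, with $L$-function
\[
L^S(s,\Pi_0)\,L^S(s,\Theta)\prod_{|i|\le m}\zeta^S(s+i).
\]
Here $\Theta$ is automorphically induced from an imaginary quadratic
field, and its archimedean parameter is a sum of $I_\ell$ with $\ell>m$.

\smallskip\noindent
(b) We have
\[
R(\xi)\ \sim\ \pi^{g+1}\frac{L(m,\Pi_0)}{L(m+1,\Pi_0)}
\ \sim\ \pi^{-g-1}\frac{L'(1-m,\Pi_0)}{L(-m,\Pi_0)} .
\]
\end{Thm}

We shall deduce this from a statement about a fixed space $V$.

\begin{Thm}\label{geom}
Let $\tau$ be a cuspidal representation of $H(\A)$ with
$\tau_\infty\cong\tau_k$. Assume that its standard Euler factors outside
$S$ are those of
\[
L^S(s,\Pi)\prod_{|i|<m}\zeta^S(s+i),
\]
where $\Pi$ is an isobaric sum of non-trivial unitary cuspidal
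representations of general linear groups. Put
\[
\lambda:=\pi^{k+1}L^S(m,\Pi)/L^S(m+1,\Pi).
\]
If $K_S$ is small enough, there is a class
$\xi\in CH^{n-k}(\Xb,2m-1)\otimes\Qb$, defined over $\Q$ and supported on
$Z$, with $R(\xi)\sim\lambda$. Its regulator is a non-zero primitive
interior eigenclass of type $(n/2,n/2)$, with $L$-function
$L^S(s,\Pi)\prod_{|i|\le m}\zeta^S(s+i)$.
\end{Thm}

By the theorems of Jacquet and Shalika \cite{JS}, the number $\lambda$ is
finite and non-zero, and the Satake eigenvalues of $\tau$ at $p\notin S$
have absolute value less than $p^m$.

\begin{Cor}\label{sym}
Let $f$ be a non-CM newform of weight $\kappa\ge5$ with trivial
character, and let $c^\pm(f)$ be its Deligne periods. Let $g\ge1$, and
let $2\le m\le\kappa-2$ with $m\equiv g+1\pmod2$. Then there is a class
$\xi$ as in Theorem~\ref{main}~(a), for $\Pi_0=\Sym^{2g}f$, such that
\[
L(m,\Sym^{2g}f)\ \sim\ \pi^{(g+1)m}
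\bigl(\pi^{\kappa-1}c^+(f)c^-(f)\bigr)^{g(g+1)/2}\,R(\xi).
\]
For even $g$, the same holds for $m=1$ if some prime divides the level
exactly once.
\end{Cor}

\begin{proof}
By \cite{NT}, the representation $\Sym^{2g}f$ is cuspidal. It has
$\ell_g=\kappa-1$ and $\epsilon\equiv g$. It is Steinberg at any prime
dividing the level exactly once. Chen's theorem \cite[Thm.~A]{Ch} gives
\[
L(m+1,\Sym^{2g}f)\sim\pi^{(g+1)(m+1)}
(\pi^{\kappa-1}c^+(f)c^-(f))^{g(g+1)/2}.
\]
Now apply Theorem~\ref{main}~(b).
\end{proof}

Theorem~\ref{main} applies equally to the standard $L$-function of a
Siegel eigenform of genus $g$ and weight $\kappa_1\ge\dots\ge\kappa_g>g$
whose transfer to $GL_{2g+1}$ is cuspidal. In that case
$\ell_g=\kappa_g-g$.

\begin{Rem}\label{scope}
(a) Let $M$ be a polarized motive of weight $0$ with the archimedean
parameter of $\Pi_0$. Then the real Deligne cohomology of $M(m)$ is a
line in $M^{0,0}$. Put
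\[
c'=\det\bigl(M_B^{(-1)^m}\to M_{dR}/F^0\bigr),\qquad
c''=\det\bigl(M_B^{(-1)^{m+1}}\to M_{dR}/F^1\bigr).
\]
Beilinson's conjecture \cite{Be} predicts a class $\xi$ with
$L(M,m)\sim\pi^{m(g+1)}c'R(\xi)$. Deligne's conjecture \cite{De} reads
$L(M,m+1)\sim\pi^{(m+1)(g+1)}c''$. Now $c'\sim c''$. Indeed, lift
rational generators of the graded pieces of $M_{dR}/F^1$ to vectors
$v_i\in M^{-\ell_i,\ell_i}$ and $v_0\in M^{0,0}$, and compare the Gram
determinants of the bases $(v_i\pm F_\infty v_i)$ of the two eigenspaces,
with $v_0$ adjoined to one of them. So, given the formula of
Theorem~\ref{main}~(b), the two predictions are equivalent.

\smallskip\noindent
(b) As in \cite{BCLR}, we attach $L$-functions to cohomology classes
through their Hecke eigenvalues. Kottwitz's conjecture, which is proved
for many orthogonal Shimura varieties in \cite{Zh}, describes the Galois
action on the eigenspace of Theorem~\ref{main}~(a). According to it, the
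only factor contributing primitive classes of type $(n/2,n/2)$ is
$\Pi_0$. We neither prove nor use this identification. Nor do we address
the integrality of $\xi$, or upper bounds for motivic cohomology.
\end{Rem}

\begin{Over}\label{over}
Section~\ref{s3} shows that $\tau$ determines compactly supported classes
$a\in H^k_c(Y,\CE_{n-k})$ with algebraic coefficients. Section~\ref{s4}
lifts them to motivic classes $\xi(a)$, using the action of $[N]$.
Section~\ref{s5} identifies $\reg\xi(a)$ with the $L^2$-harmonic
projection of an explicit form. In Section~\ref{s6} we show that this
projection equals $c\,\gamma L^m\Psi(a)$. Here $\Psi(a)$ is a residual
Eisenstein series of degree $2k$, and $\gamma$ is a parallel operator.
The constant term of $\Psi(a)$ is $\pi^{-m}\lambda$ times an algebraic
class. The norm of the regulator is thereby reduced to a rational
intersection pairing in degree $2k$, and this gives Theorem~\ref{geom}.
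Section~\ref{s7} constructs $\tau$ from $\Pi_0$ by a theta lift. The
auxiliary representation $\Theta$ fills the gaps between the $\ell_i$,
and forces the lift to be cuspidal. It contributes only critical values
to $\lambda$.
\end{Over}

\section{Harmonic forms on the hyperbolic manifolds}\label{s3}

Until the end of Section~\ref{s6}, we work under the hypotheses of
Theorem~\ref{geom}. The group $\Zx\subset\mathbb G_m(\A_f)$ and the
spherical Hecke algebra of $H$ outside $S$ act on the cohomology of $Y$.
A subscript $\tau$ will denote the part on which $\Zx$ acts trivially and
on which the coefficients of the standard Euler factors have the same
generalized eigenvalues as on $\tau$. This part is defined over $\Qb$.

For $j\in\{k,n-k\}$, let $\CH_j$ be the space of cuspidal harmonic
$\CE_j$-valued $k$-forms on $Y$ that belong to this part. Thus
\begin{equation}\label{ind}
\CH_j=\Ind_{P(\A_f)}^{G(\A_f)}
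\bigl(|t|^{j-n/2}\otimes\mathcal A\bigr)^K
\end{equation}
with normalized induction. Here $\mathcal A$ is the space of
multiplicities of $\tau_k$ in the cusp forms on $H$ with the given Euler
factors. The space $\CH_j$ is stable under complex conjugation, because
these Euler factors have real coefficients.

Recall from \cite[Section~5]{Bo} that rapidly decreasing forms compute
cohomology with compact support, and that harmonic cusp forms inject into
ordinary cohomology.

\begin{Lem}\label{cusp}
The map $\CH_j\to H^k_c(Y,\CE_j\otimes\C)_\tau$ is an isomorphism. In
particular, $\CH_j$ has a $\Qb$-structure, compatible with that of
$H^k(Y,\CE_j)$.
\end{Lem}

\begin{proof}
As representations of $H$, the two coefficient systems are isomorphic.
Let $\mathfrak u\cong\R^{n-2}$ be the Lie algebra of a horospherical
subgroup of $H$. By Kostant's theorem and \eqref{infchar}, the split
torus acts on $H^{k-1}(\mathfrak u,\bigwedge^kV^\vee)$ with normalized
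exponent $\pm(m+1)$. So each Hecke eigensystem in $H^{k-1}$ of the
Borel--Serre boundary of $Y$ has a Satake eigenvalue of absolute value
$p^{m+1}$. It is not that of $\tau$. Hence $H^k_c(Y,\CE_j)_\tau$ injects
into $H^k(Y,\CE_j)$.

An element of its image is represented by an $L^2$-harmonic form $h$, and
we must show that $h$ is cuspidal. The form $h$ takes values in
$[2^k]_{n-1}$. Its constant term is therefore a sum of components of
$SO(n-2)$-types $(2,\dots,2,b,0,\dots,0)$, with $|b|\le2$ in the $k$-th
place. The exponent $\nu$ of each component satisfies $|\nu|<m$, by the
bound on the Satake eigenvalues. Comparison with \eqref{infchar} then
forces $|b|=2$. So the constant term is tangent to the horospheres, and
takes values in $[2^k]_{n-2}$. This type does not occur in
$\bigwedge^{k-1}\mathfrak u^*\otimes\bigwedge^kV^\vee$. A non-zero
constant term would thus have a non-zero class on the boundary, which is
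impossible for an interior class.
\end{proof}

Let $*:\bigwedge^jV_\C^\vee\to\bigwedge^{n-j}V_\C^\vee$ be the Hodge star
of $q$. The group $K_\infty$ acts on the holomorphic cotangent space of
$D$ through a character times the standard representation of $SO(n)$,
which preserves $q(dz)$. Applying $*$ to the holomorphic factor of an
$(n/2,n/2)$-form therefore defines a $G(\R)$-invariant, hence parallel,
operator $\gamma$ on $X$. It preserves the wedge product of two such
forms up to sign. Let $\mathbb E$ be the parallel subbundle of
$(k,k)$-forms with fibre $[2^k]_n$. It consists of primitive forms.

The values of $a\in\CH_{n-k}$ are linear combinations of tensors
$w(dy)\otimes *w$. Here $w=w_1\wedge\dots\wedge w_k$, and the $w_i$ are
mutually orthogonal isotropic linear forms vanishing on $y$. Hence
\[
\Phi_a:=q(y)^m\varphi_0(*^{-1}a)
\]
is a section of $\mathbb E$ over $U$, homogeneous of degree $n-k$ under
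$z\mapsto tz$. Let $\star a$ be the $\CE_{n-k}$-valued
$(n-1-k)$-form obtained from $a$ by the Hodge star of $Y$. It is closed,
since $a$ is coclosed and the Cartan involution acts on its values by a
sign.

\begin{Lem}\label{point}
Let $a\in\CH_{n-k}$.

\smallskip\noindent
(a) The $(n/2,n/2)$-component of $d\log r\wedge\eta(a)$ is
$c\,\gamma L^m\Phi_a$.

\smallskip\noindent
(b) We have $d\log r\wedge\varphi_0(\star a)=c\,L^{2m}\Phi_a$.

\smallskip\noindent
(c) The form $\gamma L^m\Phi_a$ is primitive. Its component with exactly
$k$ factors $dx$ is divisible by $d\log r$.
\end{Lem}

\begin{proof}
All the forms depend on the value of $a$ at a point through
$P(\R)$-equivariant linear maps. Since $[2^k]_{n-1}$ is irreducible under
$SO(n-1)$, it is enough to treat one non-zero value.

Choose coordinates with $q=z_0^2-z_1^2-\dots-z_{n-1}^2$ and
$y=(1,0,\dots,0)$. At this point $L=\sum dx_l\wedge dy_l$,
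$d\log r=dy_0$ and $v=\partial/\partial x_0$. Let the $w_i$ span a
maximal isotropic subspace in the last $2k$ coordinates. Then $w$ is an
eigenvector of the Hodge star of these coordinates, so that
$*w=c\,w\wedge z_0\wedge\dots\wedge z_{2m-1}$. Take $a=w(dy)\otimes*w$.
We get
\[
\Phi_a=w(dy)\wedge w(dx)=c\,w(dz)\wedge w(d\bar z).
\]
This form is annihilated by the sum of the last $2k$ terms of $L$.
Furthermore
$\varphi_\theta(a)=c\,\Phi_a\wedge\bigwedge_{l=0}^{2m-1}
(dx_l+i\theta\,dy_l)$, and so
\[
d\log r\wedge\eta(a)=c\,\Phi_a\wedge dy_0\wedge\int_{-1}^1
\bigwedge_{l=1}^{2m-1}\Bigl(\frac{1+\theta}2dz_l+
\frac{1-\theta}2d\bar z_l\Bigr)d\theta .
\]
In the integral, all monomials of types $(m,m-1)$ and $(m-1,m)$ receive
the same positive rational coefficient. Put $\zeta_0=i\,dz_0$, and
$\zeta_l=dz_l$ for $l>0$. Then $-q(dz)=\sum\zeta_l^2$ and
$-2dy_0=\zeta_0+\bar\zeta_0$. The middle component is therefore
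\[
c\,\Phi_a\wedge\Bigl[\bigwedge_{l=0}^{2m-1}(\zeta_l+\bar\zeta_l)
\Bigr]^{m,m}=c\,\Phi_a\wedge\sum_{|I|=m}(*\zeta_I)\wedge\bar\zeta_I ,
\]
where $I$ and the star refer to the first $2m$ coordinates. Since
$L^m\Phi_a=c\,\Phi_a\wedge\sum_I\zeta_I\wedge\bar\zeta_I$, this proves (a).

We have also shown that $\gamma L^m\Phi_a$ is a multiple of
\[
\Phi_a\wedge[dy_0\wedge dx_1\wedge\dots\wedge dx_{2m-1}]^{m,m}.
\]
The bracket is primitive in the first $2m$ coordinates, and its component
without $dx$ is a multiple of $dy_0\wedge\dots\wedge dy_{2m-1}$. This
gives (c). Finally, both sides of (b) are non-zero algebraic multiples of
$\Phi_a\wedge\bigwedge_{l<2m}(dx_l\wedge dy_l)$.
\end{proof}

\section{Motivic classes on toroidal compactifications}\label{s4}

Let $a$ be a closed compactly supported $k$-form on $Y$ with values in
$\CE_{n-k}$. The inverse image in $U$ of a compact subset of $Y$ is
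closed in $\widehat U-Z$. So $\varphi_0(a)$ extends by zero to
$\widehat U-Z$. Denote its coboundary by
\[
b(a)\in H^{n+1}_Z(\widehat U)=H^{n+1}_Z(\Xb)\cong H_{n-1}(Z).
\]
By Lemma~\ref{homotopy}~(b), the map $b$ is defined over $\Q$.

\begin{Prop}\label{motivic}
Let $a\in H^k_c(Y,\CE_{n-k})$ be rational and invariant under $\Zx$. Then
$b(a)$ is the Betti realization of a class in
$H^{n+1}_{\mathcal M,Z}(\Xb,\Q(n-k))$ defined over $\Q$.
\end{Prop}

\begin{proof}
We have $[N]^*b(a)=N^{n-k}b(a)$ and $[N]_*[N]^*=N^n$. Hence
$[N]_*b(a)=N^kb(a)$.

By GAGA, the map $[N]$ is an algebraic endomorphism of $Z_\C$. The motive
with compact support of a torus is a sum of shifts of Tate motives
$\Q(i)$, on which the $N$-th power map acts by $N^i$. By the localization
triangles for the orbits, the Voevodsky motive $M(Z_\C)$ is annihilated
by a power of $\prod_i([N]_*-N^i)$. It thus splits into generalized
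eigenspaces $M_i$, and $M_i$ lies in the thick subcategory generated by
$\Q(i)$. This subcategory is equivalent to that of finite-dimensional
graded vector spaces, because $\mathrm{Hom}(\Q(i),\Q(i)[l])=0$ for
$l\ne0$. So every class in the $N^k$-eigenspace of $H_{n-1}(Z,\Q)$ comes
from
\[
\mathrm{Hom}\bigl(\Q(k)[n-1],M(Z_\C)\bigr)
=H^{n+1}_{\mathcal M,Z}(\Xb_\C,\Q(n-k)).
\]
Spread the motivic class out over a connected $\Qb$-variety and
specialize. We obtain a class with the same realization, defined over a
Galois number field.

It remains to see that $b(a)\otimes\Q_\ell(n-k)$ is Galois invariant, for
we may then average over the Galois group. The map $b$ is transposed to
the restriction
\[
H^{n-1}(Z)\to H^{n-1}(U)\to H^{n-1-k}(Y,\CE_k),
\]
whose middle term is the sum of the stalks of $R^{n-1}j_*\Q$ at the
cusps. The Shimura datum of a cusp has group $\mathbb G_m$, acting on
$\bigwedge^kV^\vee$ by $t^{-k}$. By Pink's $\ell$-adic counterpart of the
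theorem of \cite{BW}, see \cite[Thm.~5.3.1]{P2}, Galois acts on
$H^{n-1-k}(Y,\CE_k)\otimes\Q_\ell(k)$ through the cyclotomic character
and the natural action of $\Zx$. The invariance of $a$ therefore implies
that of $b(a)$.
\end{proof}

Choose such lifts linearly in $a$, extend the coefficients to $\Qb$, and
denote their images in $H^{n+1}_{\mathcal M}(\Xb,\Q(n-k))\otimes\Qb$ by
$\xi(a)$.

\section{Regulators and harmonic projection}\label{s5}

Let $\bH$ be the orthogonal projection onto the $L^2$-harmonic forms on
$X$. It commutes with parallel operators, and in particular preserves
types. We use two known results. First, the harmonic forms compute the
intersection cohomology of $X^*$ \cite{Lo1,SS}; they are automorphic.
Second, the class in $H^{p+q}(X)$ of an $L^2$-harmonic $(p,q)$-form lies
in $W_{p+q}$, and is of type $(p,q)$ \cite[Thm.~5.4]{HZ}.

Let $\chi=\chi_1(r/T)$, where $\chi_1$ is smooth, vanishes on $(0,1]$,
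and equals $1$ on $[2,\infty)$. We write $\rho_*$ for summation over the
fibres of $\rho$.

\begin{Prop}\label{regulator}
Let $a$ be a closed compactly supported form representing a
$\Zx$-invariant class in $H^k_c(Y,\CE_{n-k}\otimes\Qb)$. For large $T$ we
have, modulo $F^{n-k}W_\C+\Fb^{n-k}W_\C$,
\[
\reg\xi(a)=\pm\bigl[\bH\rho_*(d\chi\wedge\eta(a))\bigr].
\]
If the class of $a$ lies in $\CH_{n-k}$, the formula also holds with $a$
replaced by its cuspidal harmonic representative.
\end{Prop}

\begin{proof}
We omit $a$ from the notation. For large $T$, the map $\rho$ is injective
on the support of $\chi\varphi_\theta$, and $\rho_*(\chi\varphi_\theta)$
is smooth on $\Xb-Z$.

\emph{Step 1.} The closed form $\mu:=\rho_*(d\chi\wedge\varphi_0)$ has
compact support in $X$. By Lemma~\ref{homotopy}, its class in
$H^{n+1}_c(X)$ is represented by
$\rho_*(d\chi\wedge\varphi_1)\in F^{n-k}$, and also by
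$\rho_*(d\chi\wedge\varphi_{-1})\in\Fb^{n-k}$. The weights of
$H^{n-1}(X)$ are at least $n-1$, so that
$H^{n-1}(X,\C)=F^{n/2}+\Fb^{n/2}$. As $(n-k)+n/2>n$, the class of $\mu$
is orthogonal to $H^{n-1}(X)$. Hence $\mu=d\mu'$, with $\mu'$ compactly
supported.

The closed form $e:=\rho_*(\chi\varphi_0)-\mu'$ on $\Xb-Z$ has coboundary
$b(a)$. The usual description of the regulator of a class with supports
\cite[\S9]{Ja} now gives, up to a universal sign,
$\reg\xi(a)=e'-e''$. Here $e'\in F^{n-k}H^n(X)$ and
$e''\in\Fb^{n-k}H^n(X)$ are any classes congruent to $[e]$ modulo $W_\C$.

\emph{Step 2.} Put $w^\pm:=\rho_*(d\chi\wedge\eta^\pm)-\mu'$. These forms
have compact support, and
\begin{equation}\label{dec}
e=\rho_*(\chi\varphi_{\pm1})-d\rho_*(\chi\eta^\pm)+w^\pm ,\qquad
dw^\pm=-\rho_*(d\chi\wedge\varphi_{\pm1}).
\end{equation}
We claim that $e':=[e]-[\bH w^+]$ lies in $F^{n-k}H^n(X)$. Equivalently,
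it is orthogonal to $F^{k+1}H^n_c(X)$.

Let $\partial=\Xb-X$. The space $H_c^*(X)$, with its Hodge filtration, is
computed by the Dolbeault resolution $\mathcal T$ of
$\Omega^\bullet_{\Xb}(\log\partial)(-\partial)$. If
$u_1\cdots u_l=0$ is a local equation of $\partial$, the coefficients of
a section of $\mathcal T$ in the logarithmic frame are
$O(|u_1\cdots u_l|)$. In the same frame, the invariant metric and its
inverse have logarithmic growth \cite[Thm.~3.1]{Mu}. So do
$\rho_*(\chi\varphi_\theta)$ and $\rho_*(\chi\eta^\pm)$. Gaffney's
theorem \cite{Ga} says that $\int d\beta=0$ on a complete manifold
whenever $\beta$ and $d\beta$ are integrable. It shows that the
Poincar\'e pairing of a closed $\alpha\in\mathcal T$ with $[e]$ or
$[\bH w^+]$ is the integral of the wedge product. It also justifies the
integrations by parts below.

Let $\alpha\in F^{k+1}\mathcal T^n$ be closed. Then $\alpha$ annihilates
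$F^{n-k}$, and \eqref{dec} gives
$\int e\wedge\alpha=\int w^+\wedge\alpha$. By the K\"ahler identities,
$\Delta=2(d\bar\partial^*+\bar\partial^*d)$. With
$g_t:=\int_0^te^{-s\Delta}w^+ds$, we obtain
\[
w^+-e^{-t\Delta}w^+=2\,d\bar\partial^*g_t+2\,\bar\partial^*dg_t .
\]
The first term on the right integrates to zero against $\alpha$. The
second lies in $F^{n-k}$, because $dw^+$ does. Letting $t\to\infty$, we
get $\int w^+\wedge\alpha=\int\bH w^+\wedge\alpha$. This proves the claim.

In the same way, $e'':=[e]-[\bH w^-]$ lies in $\Fb^{n-k}$. The classes
$[\bH w^\pm]$ lie in $W_\C$, and $w^+-w^-=\rho_*(d\chi\wedge\eta)$. The
formula follows.

\emph{Step 3.} The cuspidal representative differs from $a$ by $d\beta$,
with $\beta$ and $d\beta$ rapidly decreasing. Let $h$ be an
$L^2$-harmonic form of type $(p,n-p)$, with $k<p<n-k$. It has moderate
growth, so
\[
\int_Ud\chi\wedge\eta(d\beta)\wedge h
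=\int_Ud\chi\wedge\bigl(\varphi_1(\beta)-\varphi_{-1}(\beta)
-d\eta(\beta)\bigr)\wedge h=0 ,
\]
by considering types and by Stokes' theorem. Hence the relevant
components of the harmonic projection are unchanged.
\end{proof}

\section{Residues of Eisenstein series}\label{s6}

Put $f:=r\,d\chi/dr$. For $a\in\CH_{n-k}$, define
\[
\Psi(a):=\bH\rho_*(f\,\Phi_a).
\]
This is an $L^2$-harmonic section of $\mathbb E$.

\begin{Prop}\label{eis}
The form $\Psi(a)$ is the residue at $s=m$ of the Eisenstein series
$E(s):=\rho_*(r^{s-m}\Phi_a)$. Its constant term along $P$ is
\[
\pi^{-m}\lambda\ \varphi_0(\mathsf Na),
\]
where $\mathsf N:\CH_{n-k}\to\CH_k$ is a linear map defined over $\Qb$.
If $K_S$ is small enough, then $\mathsf N\neq0$. The constant terms along
the other proper standard parabolic subgroups vanish.
\end{Prop}

\begin{proof}
The series $E(s)$ is induced from cusp forms $|t|^s\otimes\tau'$ on the
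Levi subgroup of the maximal parabolic $P$. This gives the last claim.
We use Langlands' theory in relative rank one
\cite[II.1, IV.3.11, VI.2]{MW}. The poles of $E(s)$ in
$\mathrm{Re}\,s>0$ are simple. The projection of $\rho_*(f\Phi_a)$ to the
discrete spectrum is the sum of the residues of $\hat f(s)E(s)$ at these
poles, where $\hat f(s)=\int fr^{m-s}dr/r$. By \eqref{infchar}, the
Laplacian acts on $E(s)$ by a non-zero multiple of $s^2-m^2$. As
$\hat f(m)=1$, the first claim follows.

The constant term of $\Psi(a)$ is the residue of the global intertwining
operator. Represent the Weyl element by $\iota\varsigma$. Here $\iota$ is
the reflection in a negative vector of the hyperbolic plane, and
$\varsigma\in O(V)(\Q)$ is the reflection in a negative vector of $V$.
Pull-back by $\varsigma$ preserves $\mathcal A$ and its $\Qb$-structure.
So at the real place we may use $\iota$ and work in full orthogonal
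groups. By the formula of Gindikin--Karpelevich, the operator is
\begin{equation}\label{GK}
M_\infty(s)\cdot\frac{L^S(s,\Pi)}{L^S(s+1,\Pi)}\cdot
\frac{\zeta^S(s-m+1)}{\zeta^S(s+m)}\cdot\bigotimes_{p\in S}M_p(s).
\end{equation}

Let us compute $M_\infty(m)$ on the $K_\infty$-type $[2^k]_n$. Put
$d=n-2$ and $\nu=m-1$. The representation induced from
$|t|^s\otimes\tau_k$ is a quotient of the principal series $I(s,\nu)$,
induced from $|\cdot|^s\otimes|\cdot|^\nu\otimes[2^k]_d$. The type
$[2^k]_d$ occurs exactly once in $[2^k]_n$, as the subspace $E''$ of
tensors in the last $d$ variables. Hence $M_\infty(s)$ acts by a scalar.
It is the product of the scalars of the three rank one operators
\[
I(s,\nu)\to I(\nu,s)\to I(\nu,-s)\to I(-s,\nu),
\]
all of which converge at $s=m$.

The first and the third are integrals over copies of $SL_2(\R)$, whose
maximal compact subgroups fix $E''$ pointwise. At $s=m$ their scalars are
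\[
\int_\R(1+x^2)^{-1}dx\sim\pi\qquad\text{and}\qquad
\int_\R(1+x^2)^{-m}dx\sim\pi .
\]
The second is an integral over a copy of $O(1,d+1)$. Its scalar is
\[
\int_{\R^d}(1+|x|^2)^{-s-d/2}\,\langle\kappa_xe,e\rangle\,dx ,
\]
where $e\in E''$ is a unit vector, and $\kappa_x\in O(d+1)$ is the
reflection in the vector $(1,x)$. Take $e=w\otimes w$, and write
$x=(x',x'')\in\R^{2k}\oplus\R^{2m-2}$, with $w$ supported in the first
summand. Then
$\langle\kappa_xw,w\rangle=1-|x'|^2/(1+|x|^2)$. Integrating first over
$x'$ and then over $x''$, we find the scalar
\[
\int_{\R^d}\frac{(1+|x''|^2)^2\,dx}{(1+|x|^2)^{s+d/2+2}}
=\pi^{d/2}\,\frac{\Gamma(s+m+1)}{\Gamma(s+m+k+1)}\,
\frac{\Gamma(s)}{\Gamma(s+m-1)} .
\]
The measures used here differ from the real component of the Tamagawa
measure by algebraic factors. Thus $M_\infty(m)\sim\pi^{k+m+1}$.

The two middle factors of \eqref{GK} together have a simple pole at
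$s=m$. Since $\zeta^S(2m)\sim\pi^{2m}$, the residue of the product of the
first three factors is $\sim\pi^{-m}\lambda$.

Finally, decompose $\mathcal A$ into irreducible modules over $\Qb$, and
use \eqref{ind}. On each of them $M_p(s)$ is a rational function of
$p^{-s}$ defined over $\Qb$ \cite[IV.1]{Wa}. It does not vanish
identically at any $s$, as one sees on functions supported in the big
cell. The poles of \eqref{GK} being simple, no $M_p$ has a pole at $s=m$.
So $\bigotimes_{p\in S} M_p(m)$ is defined over $\Qb$, and is non-zero at
some level. A constant multiple of it is the map $\mathsf N$.
\end{proof}

From now on, assume that $\mathsf N\ne0$. Put
$\omega(a):=\gamma L^m\Psi(a)$. This form is $L^2$-harmonic of type
$(n/2,n/2)$, and it is primitive by Lemma~\ref{point}~(c).

\begin{Cor}\label{formula}
For algebraic $a\in\CH_{n-k}$, we have $\reg\xi(a)=c\,[\omega(a)]$.
\end{Cor}

\begin{proof}
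We have $d\chi=f\,d\log r$. By Proposition~\ref{regulator} and
Lemma~\ref{point}~(a), the formula holds for the components of type
$(n/2,n/2)$.

As in the preceding proof, $\bH\rho_*(d\chi\wedge\eta(a))$ is a residue
at $s=m$. Its coefficients generate a unitary quotient of a multiple of
$\Ind(|t|^m\otimes\tau_k)$, hence a multiple of the Langlands quotient
$J$. By Proposition~\ref{eis}, $J$ contains $[2^k]_n$. It has trivial
infinitesimal character. By \cite{VZ}, its constituents on the identity
component are modules $A_{\mathfrak q}$ with Levi subgroup
$U(1)^k\times SO(2,2m)$. Their cohomology has types $(p,p)$ only, so the
other components vanish.
\end{proof}

\begin{Lem}\label{interior}
The class of $\omega=\omega(a)$ is interior, and
$\int_X[\omega]\cup[\omega]=\int_X\omega\wedge\omega$.
\end{Lem}

\begin{proof}
The constant term $\omega_P$ is a multiple of
$\gamma L^m\varphi_0(\mathsf Na)$. It is closed, independent of $x$, and
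homogeneous of degree $k$. Write $\omega_P=\sum\omega_j$, where
$\omega_j$ has $j$ factors $dx$. Each $\omega_j$ is closed. For the field
$\mathsf e=\sum y_l\,\partial/\partial y_l$, Cartan's formula gives
$d\iota_{\mathsf e}\omega_j=(k-j)\omega_j$. By Lemma~\ref{point}~(c), we
have $\omega_k=d\log r\wedge\iota_{\mathsf e}\omega_k$. Therefore
$\omega_P=d\alpha$, with
\[
\alpha:=\log r\cdot\iota_{\mathsf e}\omega_k
+\sum_{j\ne k}(k-j)^{-1}\iota_{\mathsf e}\omega_j .
\]
Put $\omega^T:=\omega-d\rho_*(\chi\alpha)$; the sum is locally finite.
Since the other constant terms vanish,
\[
\omega^T=\wedge^T\omega+\rho_*\beta_T ,\qquad
\beta_T:=(1_{r>T}-\chi)\,\omega_P-d\chi\wedge\alpha ,
\]
where $\wedge^T$ is Arthur's truncation. Both summands are rapidly
decreasing: the first by \cite[I.2.13]{MW}, the second by
\cite[II.1.10]{MW}, as $\beta_T$ is cuspidal and supported in
$T\le r\le2T$. So $[\omega]$ is interior, and its self-intersection is
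$\int\omega^T\wedge\omega$ for all large $T$.

Let $T\to\infty$. The operator $\wedge^T$ is an orthogonal projection,
and $\wedge^T\omega$ eventually equals $\omega$ on each compact set.
Hence $\wedge^T\omega\to\omega$ weakly in $L^2$. Finally
\[
\int_X\rho_*\beta_T\wedge\omega=\int_U\beta_T\wedge\omega_P
=O(T^{2k-n}\log T),
\]
because $|\omega_P|=O(r^k)$ and the volume element of $U$ is a multiple
of $r^{-n}dr/r$. This tends to zero.
\end{proof}

The boundary of $X^*$ has codimension $n-1>2k$. Hence intersection
cohomology agrees with $H^{2k}(X)$ in degree $2k$, and each class in
$H^{2k}(X,\C)$ has a unique $L^2$-harmonic representative. On these
representatives, define
\[
B(\Psi,\Psi'):=\int_X(L/2\pi)^{2m}\wedge\Psi\wedge\Psi' .
\]
Let $\res:H^{2k}(X)\to H^k(Y,\CE_k)$ be $\rho^*$ followed by the
projection of Lemma~\ref{homotopy}~(b). It is defined over $\Q$.

\begin{Lem}\label{rational}
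(a) The form $B$ is rational on $H^{2k}(X,\Q)$.

\smallskip\noindent
(b) The class $\Psi(a)$ is $B$-orthogonal to the kernel of $\res$.
\end{Lem}

\begin{proof}
(a) Embed $X^*$ by $\phi=(s_0:\dots:s_l)$, using modular forms of some
weight $\kappa$. Let $\Omega$ be the integral Fubini--Study form. Then
\[
\phi^*\Omega-\kappa L/2\pi=\frac i{2\pi}\partial\bar\partial u,\qquad
u=\log\Bigl(q(y)^\kappa\sum|s_i|^2\Bigr).
\]
Cover $X$ by finitely many Siegel sets, each with the tube coordinates of
a cusp. On each of them, and on a neighbourhood of fixed radius,
$\sum|s_i|^2$ is bounded above and away from zero, since the $s_i$ have
no common zero on $X^*$. By Cauchy's inequalities, $d\phi$ and $du$ are
bounded in the invariant metric.

As $\dim(X^*-X)=1<2m$, some linear subspace of codimension $2m$ avoids
$\phi(X^*-X)$. Let $\Omega'$ be a Thom form of this subspace with small
support. Then $\varrho:=\kappa^{-2m}\phi^*\Omega'$ represents a rational
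class in $H^{4m}_c(X)$, and $(L/2\pi)^{2m}-\varrho$ is the differential
of a bounded form. Gaffney's theorem gives
$B(\Psi,\Psi')=\int\varrho\wedge\Psi\wedge\Psi'$, which is rational on
rational classes.

(b) Let $\Psi'$ be harmonic. Then so is $L^{2m}\Psi'$. By
Lemma~\ref{point}~(b),
\[
\int_X\Psi(a)\wedge L^{2m}\Psi'=\int_Uf\,\Phi_a\wedge L^{2m}\Psi'
=c\int_Ud\chi\wedge\varphi_0(\star a)\wedge\Psi' .
\]
The form $\star a$ is closed and rapidly decreasing. The last integral is
thus, up to sign, the Poincar\'e pairing of
$[\star a]\in H^{n-1-k}_c(Y,\CE_{n-k})$ with $\res\Psi'$.
\end{proof}

\section{Theta lifts to hyperbolic manifolds}\label{s7}

This section is the only one to use the endoscopic classification for
symplectic groups \cite{Ar}, whose last ingredients are provided by
\cite{AGI,HD}. Let $\Pi_0$ and $m$ satisfy (H1) and (H2). Recall that
self-dual regular algebraic cuspidal representations are tempered at all
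places \cite{Ca}.

\begin{Prop}\label{exist}
There are $k$, $V$ and $\tau$ satisfying the hypotheses of
Theorem~\ref{geom}, with
$\Pi=\Pi_0\boxplus\Pi_1\boxplus\dots\boxplus\Pi_u$. For $i\ge1$, the
representation $\Pi_i$ is induced from a regular algebraic cuspidal
representation of an odd general linear group over an imaginary quadratic
field $F$. Its archimedean parameter is a sum of $I_\ell$ with $\ell>m$.
\end{Prop}

Let $S_l$ be the $l$-dimensional irreducible representation of the factor
$SL_2$ of the Weil--Deligne group. We shall use the following theorem of
Atobe and Gan \cite[Thm.~4.1]{AG}. Let $\varepsilon$ be a quadratic
character of $\Q_p^\times$, and $\sigma_p$ a tempered representation of
$Sp_{2k}(\Q_p)$ with parameter $\phi\otimes\varepsilon$. Let $l\ge-1$ be
the largest odd integer such that
\begin{enumerate}
\item[(i)] $\phi$ contains $S_1,S_3,\dots,S_l$;
\item[(ii)] $S_1,\dots,S_{l-2}$ occur in $\phi$ with odd multiplicity;
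\item[(iii)] the character of the component group attached to $\sigma_p$
takes alternating values on $S_1,\dots,S_l$.
\end{enumerate}
Then the theta lifts of $\sigma_p$ to the two Witt towers of
even-dimensional quadratic spaces with discriminant $\varepsilon$ first
occur in dimensions $2k+1-l$ and $2k+3+l$.

\begin{proof}[Proof of Proposition~\ref{exist}]
\emph{Step 1: the parameter.} If $m=1$, let $p_0$ be a prime as in (H2).
Otherwise let $p_0$ be any prime at which $\Pi_0$ is unramified. Choose
an elliptic curve $A/\Q$ with multiplicative reduction at $p_0$, and an
imaginary quadratic field $F$ in which $p_0$ is inert. Let $p_1\neq p_0$
be an inert prime at which $\Pi_0$ and $A$ are unramified.

For large $k\ge m$, partition
\[
\{m+1,\dots,m+k\}-\{\ell_1,\dots,\ell_g\}
\]
into intervals $[t_i-j_i,t_i+j_i]$, $1\le i\le u$, as follows. Each of
the values $1,\dots,m-2$ is taken by exactly one $j_i$, and all the other
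$j_i$ are zero. If $m\ge2$, we require the number of vanishing $j_i$ and
the multiplicity of $S_1$ in the parameter of $\Pi_{0,p_0}$ to have odd
sum. This can be arranged by increasing $k$ by one.

Choose characters $\vartheta_i$ of $\A_F^\times/F^\times\A^\times$ with
the following components:
\begin{itemize}
\item $\vartheta_{i,\infty}=(z/\bar z)^{t_i}$;
\item $\vartheta_{i,p_0}=1$ if $m\ge2$, and $\vartheta_{i,p_0}^2\neq1$ if
$m=1$;
\item the $2u$ characters $\vartheta_{i,p_1}^{\pm1}$ are distinct.
\end{itemize}
They exist because the product of the three local groups
$F_v^\times/\Q_v^\times$ is a compact subgroup of the compact group
$\A_F^\times/F^\times\A^\times$. By \cite{NT}, we can define $\Pi_i$ as
the automorphic induction of $\vartheta_i\otimes\Sym^{2j_i}A_F$. Its
archimedean parameter is the sum of the $I_\ell$ with $\ell$ in the
$i$-th interval. This shows that $\Pi_i$ is cuspidal, and, being
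self-dual, of orthogonal type.

Let $\Pi$ be the isobaric sum of $\Pi_0,\dots,\Pi_u$, and $\varepsilon$
its central character. By (H1), we have
$\varepsilon_\infty(-1)=(-1)^{k+m+1}$. The representation
$\Pi\otimes\varepsilon$ is a generic elliptic parameter for $Sp_{2k}$.
Its archimedean packet contains the holomorphic discrete series
$\sigma_\infty$ of scalar weight $\kappa:=n/2+1$.

\emph{Step 2: the symplectic cusp form.} If $m\ge2$ and $i\geq1$, the
parameter of $\Pi_{i,p_0}$ is the sum of $S_{2j_i+1}$ and its unramified
quadratic twist. So $\Pi_{p_0}$ contains $S_1,\dots,S_{2m-3}$ with odd
multiplicities, and does not contain $S_{2m-1}$. If $m=1$, it does not
contain $S_1$. In both cases we can choose $\sigma_{p_0}$ in the local
packet with $l=2m-3$.

At $p\ne p_0,p_1$, let $\sigma_p$ correspond to the trivial character of
the component group. At $p_1$, the irreducible orthogonal representation
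induced from $\vartheta_{i,p_1}$ has odd multiplicity in $\Pi_{i,p_1}$,
and does not occur in the other summands. So the global component group
$\{\pm1\}^u$ injects into the local one at $p_1$. We can therefore choose
$\sigma_{p_1}$ so that the product of all the local characters is
trivial. By Arthur's multiplicity formula \cite[Thm.~1.5.2]{Ar}, the
representation $\sigma=\otimes\sigma_v$ occurs in the discrete spectrum.
It is cuspidal, since $\sigma_\infty$ is tempered \cite{Wl}.

\emph{Step 3: the quadratic space.} We choose local spaces $V'_v$ of
dimension $n$ and discriminant $\varepsilon_v$. At infinity, take
signature $(n-1,1)$; it has the right discriminant. At $p_0$, take a
tower in which $\sigma_{p_0}$ first occurs in dimension $2k+3+l=n$. At
each other prime, take a space to which $\sigma_p$ lifts. This is
possible as $n\ge2k+2$, and at almost all primes we take the unramified
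space.

There is a prime at which both Hasse invariants are allowed. If $m=1$, it
is $p_0$. If $m\ge2$, it is any prime at which $\Pi$ is unramified,
because there $l\le1$ and $2k+3+l\le n$. So we can arrange that the
$V'_v$ come from a space $V'$ over $\Q$. Put $V:=-V'$.

\emph{Step 4: the lift.} The theta lift of $\sigma$ to the anisotropic
kernel of $V'$ vanishes, by our choice at $p_0$. Its lift to $O(V')$ is
therefore cuspidal. Since $2k+1<n\le4k+2$, the Rallis inner product
formula \cite[Thm.~1.2]{GQT} applies. It expresses the inner products of
lifts as the finite non-zero value $L(m,\Pi)$ times normalized local
doubling integrals. At a finite place the local functional is non-zero,
because the local lift is \cite[Section~11]{GQT}.

At infinity, write the Weil representation as the tensor product of those
for signatures $(n-1,0)$ and $(0,1)$. In the first, take the Gaussian
times the harmonic polynomial $\det(\langle x_i,w_j\rangle)^2$. This is a
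lowest weight vector of scalar weight $\kappa+\frac12$, and it generates
$[2^k]_{n-1}$ under $O(n-1)$. In the second, take the Gaussian, of weight
$-\frac12$. Pair their product with the lowest weight vector of
$\sigma_\infty$. The doubling integral is the integral over
$Sp_{2k}(\R)$ of the product of the matrix coefficients. In Cartan
coordinates its integrand is $\prod_i(\cosh t_i)^{-2\kappa-1}$. It
converges and is positive.

We thus get a non-zero cusp form of $K$-type $[2^k]_{n-1}$, invariant
under $-1\in H(\R)$. A translate by an element of $O(V)(\A_f)$ has
non-zero restriction to $H(\A)$. Let $\tau$ be an irreducible constituent
of the representation it generates. The correspondence of infinitesimal
characters gives \eqref{infchar}. Being unitary and containing
$[2^k]_{n-1}$, the representation $\tau_\infty$ has cohomology in degree
$k$ \cite[II.3.1]{BoW}. Hence it is $\tau_k$. The unramified theta
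correspondence gives the required Euler factors.
\end{proof}

\section{Proof of the main result}\label{s8}

\begin{proof}[Proof of Theorem~\ref{geom}]
Choose $K_S$ with $\mathsf N\ne0$. By Proposition~\ref{eis}, there is
$a\in\CH_{n-k}$ with $\Psi(a)\neq0$. This form is primitive of type
$(k,k)$, so that $B(\Psi(a),\overline{\Psi(a)})\neq0$. Moreover
$\overline{\Psi(a)}=c\,\Psi(\bar a)$. The symmetric bilinear form
$B(\Psi(\cdot),\Psi(\cdot))$ on $\CH_{n-k}$ is thus non-zero. By
Lemma~\ref{cusp}, we can choose an algebraic $a$ with
$B(\Psi(a),\Psi(a))\ne0$.

Put $\Psi_1:=\pi^m\lambda^{-1}\Psi(a)$, and consider the set
\[
\{\Psi\in H^{2k}(X,\C):\ \res\Psi=\mathsf Na,\quad
B(\Psi,\ker\res)=0\}.
\]
It contains $\Psi_1$, by Proposition~\ref{eis} and
Lemma~\ref{rational}~(b). By Lemma~\ref{rational}~(a), it is an affine
subspace defined over $\Qb$, so it has an algebraic point. Two of its
elements differ by a vector in $\ker\res$, which is orthogonal to both.
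Hence $B(\Psi,\Psi)$ is constant on it, and
$B(\Psi_1,\Psi_1)\in\Qb^\times$.

Let $\xi:=\xi(a)$, as in Proposition~\ref{motivic}. By
Corollary~\ref{formula} and Lemma~\ref{interior}, its regulator is
interior, primitive and of type $(n/2,n/2)$, and
\[
R(\xi)^2\sim\int_X\omega(a)\wedge\omega(a)
=\pm(2\pi)^{2m}B(\Psi(a),\Psi(a))
=\pm4^m\lambda^2B(\Psi_1,\Psi_1)\sim\lambda^2 .
\]
In particular, the regulator is non-zero. Finally, the Satake eigenvalues
of $\omega(a)$ are those of $\tau$ together with $p^{\pm m}$, since it is
a residue at $s=m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{geom} to the representation $\tau$ of
Proposition~\ref{exist}. This gives (a), with
$\Theta=\Pi_1\boxplus\dots\boxplus\Pi_u$.

Write $\Lambda$ for completed $L$-functions. In the ratio
$\Lambda(m,\Pi_i)/\Lambda(m+1,\Pi_i)$, each summand $I_\ell$ contributes
an archimedean factor $\sim\pi$. So does $\mathrm{sgn}^\epsilon$, since
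$m+\epsilon$ is odd. The Euler factors at primes in $S$ take non-zero
algebraic values at $m$ and $m+1$, by temperedness and \cite{Cl}. Hence
\[
R(\xi)\sim\lambda\sim\prod_{i=0}^u
\frac{\Lambda(m,\Pi_i)}{\Lambda(m+1,\Pi_i)} .
\]
For $i\geq1$, the points $m$ and $m+1$ are both critical for $\Pi_i$,
because all its $\ell$ exceed $m$. Raghuram's theorem \cite{Ra} states
that the ratio of two successive critical values of the completed
$L$-function of a cohomological cusp form on $GL_{2j+1}$ over a CM field
is algebraic, provided the denominator is non-zero. So these factors lie
in $\Qb^\times$, and
\[
R(\xi)\sim\frac{\Lambda(m,\Pi_0)}{\Lambda(m+1,\Pi_0)}
\sim\frac{\Lambda(1-m,\Pi_0)}{\Lambda(-m,\Pi_0)} ,
\]
by the functional equation. The Gamma factor has a simple pole at $1-m$
and is regular at $-m$. Evaluating it at the four points gives the two
formulae of (b).
\end{proof}

\end{document}
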